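\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main theorem}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\KMW}{\mathbf K^{\mathrm{MW}}}
\newcommand{\KM}{\mathbf K^{\mathrm M}}
\newcommand{\bI}{\mathbf I}
\newcommand{\bH}{\mathbf H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bP}{\mathbf P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\tGr}{\widetilde{\mathrm{Gr}}}
\newcommand{\tY}{\widetilde Y}
\newcommand{\Spin}{\mathrm{Spin}}
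\newcommand{\GW}{\mathrm{GW}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lbir}{L_{\mathrm{bir}}}

\title[Higher $\A^1$-homotopy sheaves of split groups]
{Higher $\A^1$-Homotopy Sheaves of Split Simple Groups
from Affine Bruhat Cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split almost simple simply connected group over a perfect
field, of rank at least three and not of type $C$. We find the exact
range in which $G$ has the $\A^1$-homotopy sheaves of the motivic
Eilenberg--Mac Lane space $K(\Z(2),3)$, and we compute the first sheaf
at which the two differ. For $F_4,E_6,E_7,E_8$ this happens in degrees
$3,4,5,7$, and the additional sheaves are $\bI^5,\KM_5,\KMW_6,\KMW_8$.
The result is integral and holds in every characteristic. It extends
Morel--Sawant's motivic Matsumoto theorem beyond degree one. As an
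application, Nisnevich locally trivial $E_8$-torsors on a smooth affine
variety $X$ of dimension at most seven are classified by $CH^2(X)$,
and this bound is sharp.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A simple simply connected compact Lie group has $\pi_2=0$ and
$\pi_3=\Z$. Using the cells of its loop space, Bott and Samelson showed
that an exceptional group resembles $K(\Z,3)$ well beyond these degrees
\cite{Bott,BottSamelson}. The next nonzero homotopy groups of
$F_4,E_6,E_7,E_8$ occur in degrees $8,9,11,15$. In particular, the
$E_8$-bundles on a complex of small dimension are classified by one
class in $H^4$.

For a split almost simple simply connected group $G$ over a field,
Morel--Sawant proved the algebraic counterpart of $\pi_3=\Z$: the
$\A^1$-fundamental sheaf is $\KM_2$, except in symplectic type, where
it is $\KMW_2$ \cite{MorelSawant}. They introduced cellular
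$\A^1$-homology for this purpose. Liu--Liu have determined the
cellular complexes of all split flag varieties in every degree, in
characteristic different from two \cite{LiuLiu}. The general
comparison with $\A^1$-homology, however, gives only an isomorphism in
degree one and a surjection in degree two
\cite[Corollary~2.30]{MorelSawant}. These complexes therefore do not
give the higher homotopy sheaves of $G$ and $G/B$, which govern the
classification of torsors.

We compute those sheaves in the whole Bott--Samelson range, and in the
first degree beyond it. Write $\bpi_i$ for the $\A^1$-homotopy sheaves
and $\cH^j$ for the Nisnevich sheaf associated with $H^j(-,\Z(2))$.
Thus $\cH^2=\KM_2$, and $\cH^1=\mathbf K_3^{\mathrm{ind}}$ is
indecomposable $K_3$. Let $\bI^q$ be the sheaf of $q$-th powers of
the fundamental ideal of the Witt ring. The Brylinski--Deligne
extension of $G$ by $\KM_2$ determines a map
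\[
 \rho:G\longrightarrow K(\Z(2),3),\qquad
 \bpi_i\bigl(K(\Z(2),3)\bigr)=\cH^{3-i}.
\]

\begin{mainthm}
Let $k$ be a perfect field, and let $G$ be a split almost simple simply
connected $k$-group of rank $r\geq3$, not of type $C$. Define $n=n(G)$
and $\bM_G$ by the following table.
\[
\begin{array}{c|c|c}
 G & n & \bM_G\\ \hline
 A_r & 2 & \KM_3\\
 B_3,\ B_4 & 3 & \KMW_4\oplus\bI^5\\
 D_4 & 3 & (\KMW_4)^2\oplus\bI^5\\
 B_r,\ D_r\ (r\geq5) & 3 & \KMW_4\\
 F_4 & 3 & \bI^5\\
 E_6 & 4 & \KM_5\\
 E_7 & 5 & \KMW_6\\
 E_8 & 7 & \KMW_8
\end{array}
\]
Then $\rho$ induces isomorphisms $\bpi_i(G)\cong\cH^{3-i}$ for $i<n$,
and an exact sequence
\[
 0\longrightarrow\bM_G\longrightarrow\bpi_n(G)
 \longrightarrow\cH^{3-n}\longrightarrow0.
\]
\end{mainthm}

Thus the split group $E_8$ is a smooth affine model for the first six
Postnikov stages of $K(\Z(2),3)$. No prime is inverted, and the
Beilinson--Soul\'e conjecture is not assumed. In degrees at least two
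the theorem also gives the homotopy sheaves of $G/B$. For a smooth
affine $k$-scheme $X=\operatorname{Spec}R$, it yields bijections
\[
 H^1_{\mathrm{Nis}}(X,G)\cong CH^2(X)\quad(\dim X\leq n),\qquad
 G(R)/E(R)\cong H^1(X,\KM_2)\quad(\dim X<n),
\]
where $E(R)$ is the elementary subgroup.

The proof replaces the Bruhat cells of $G/B$ by those of the affine
Grassmannian $\Gr$, which is the $\Gm$-loop space of $G$ by Bachmann's
theorem \cite{BachmannGr}. Let $F_G$ be the fiber of $\rho$. Its
$\Gm$-loop space is a $\Gm$-torsor over $\Gr$. We show that the
Schubert cells give an unstable motivic cell structure, although their
closures are usually singular. The cells of dimension at most $n+1$
lie in projective spaces and quadrics, apart from type $B_3$, which we
deduce from $D_4$. The first homotopy sheaf of the torsor then follows
from two residue computations. Taking $\Gm$-loops discards birational
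sheaves, but $F_G$ has no reduced cohomology with birational
coefficients. This lets us recover $\bpi_n(F_G)$ from its contraction.

Several cases have been treated before. In type $A_r$ with $r\geq3$,
the sequence is the familiar one for $K_3$. The first unstable sheaves
of the symplectic groups and of $SL_3$ were studied by Asok--Fasel
\cite{AsokFasel}. Asok--Hoyois--Wendt computed $\bpi_2(G_2)$ and
classified generically split octonion algebras in dimension at most
three \cite{AHWOct}. These are the types omitted from the table.
Spin groups are treated through degree two in \cite{AHWOct,WendtSpin}.
In characteristic different from two, the row for large orthogonal
groups is also accessible from the slices of Hermitian $K$-theory
\cite{BachmannSlices}. To our knowledge, the assertions for
$F_4,E_6,E_7,E_8$ in degrees at least two are new.

The use of loop cells goes back to Bott. The affine Grassmannians of
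special linear groups are used to study $\Gm$-loops in
\cite{ABHWhitehead,BachmannHopkins}, and cell structures arising from
torus actions on smooth varieties appear in \cite{WendtCells}. Our
birational argument rests on a theorem of Levine
\cite{Levine,BachmannElmanto} and is close in spirit to the weak
cellularity methods of \cite{ABHFreudenthal}. The residue producing
$\eta$ is the one used in \cite[Lemma~4.1]{LiuLiu}.

Section~\ref{sec:class} constructs $\rho$ and explains how to remove a
$\Gm$-loop. Section~\ref{sec:cells} gives the cell structure, and
Section~\ref{sec:comparison} proves the main theorem. Applications
follow in Section~\ref{sec:applications}, and Section~\ref{sec:e8}
works out type $E_8$.

\section{The basic class and birational coefficients}
\label{sec:class}

We fix a perfect field $k$ of any characteristic and a split almost
simple simply connected $k$-group $G$. A presheaf on smooth
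$k$-schemes is identified with the motivic space it defines. We write
$\bH_i$ for $\A^1$-homology and $BG$ for the classifying space of
Nisnevich locally trivial torsors. The group $G$ is $\A^1$-connected,
and $\Omega BG\simeq G$. Coefficient sheaves are always strictly
$\A^1$-invariant. We use the following results of Morel \cite{Morel}.

\begin{enumerate}[label=(M\arabic*),leftmargin=*]
\item The sheaves $\bpi_i$ are strictly $\A^1$-invariant for $i\geq2$,
and for $i=1$ if abelian. Motivic localization preserves
connectivity. An $(m-1)$-connected space, $m\geq2$, has
$\bpi_m\cong\bH_m$. If $\widetilde\bH_i(X)=0$ for $i<m$, then
$\widetilde H^m(X,\bP)=\Hom(\widetilde\bH_m(X),\bP)$.
\item For $q\geq1$, the first reduced homology sheaf of
$\A^q\setminus0\simeq S^{q-1}\wedge\Gm^{\wedge q}$ is $\KMW_q$, in
degree $q-1$. Moreover $\Hom(\KMW_q,\bP)=\bP_{-q}(k)$.
\item Contraction is exact. For a pointed connected space $X$, the
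space $\Omega_{\Gm}X$ is connected and
$\bpi_i(\Omega_{\Gm}X)=\bpi_i(X)_{-1}$.
\item The cohomology of a smooth scheme with coefficients in $\bP$ is
computed by the Rost--Schmid complex. A point $x$ of codimension $c$
contributes $\bP_{-c}(k(x))$, twisted by the normal determinant.
\end{enumerate}

Put $h=1+\langle-1\rangle$ and $\epsilon=-\langle-1\rangle$, so that
$h\eta=0$ and $\epsilon\eta=\eta$. We have $\KMW_q/\eta=\KM_q$ and
$\KMW_q/h=\bI^q$, and the kernel of $\KMW_q\to\KM_q$ is $\bI^{q+1}$
\cite{MorelIdeal}. In characteristic two one may take
$\KMW_q/h$ as the definition of $\bI^q$. In that case $h=2$, and we
only use that these quotients and kernels are killed by $2$.

Contraction has the left adjoint $\bP\mapsto\bP(1)=\KMW_1\otimes\bP$,
with the tensor product of strictly $\A^1$-invariant sheaves. Call
$\bP$ \emph{presented} if it is the cokernel of a map between finite
sums of sheaves $\KMW_q$ with $q\geq1$. For such $q$ we have
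$\KMW_q(1)=\KMW_{q+1}$, and the unit $\KMW_q\to(\KMW_{q+1})_{-1}$ is an
isomorphism. Both functors are right exact. Hence
\begin{equation}\label{eq:unit}
 \bP\xrightarrow{\ \sim\ }\bP(1)_{-1}\quad\text{for presented }\bP,
 \qquad \KM_q(1)=\KM_{q+1},\qquad \bI^q(1)=\bI^{q+1}.
\end{equation}

A motivic space is \emph{birational} if it takes dense open immersions
to equivalences. The localization $\Lbir$ onto birational spaces
preserves finite products \cite[\S3]{BachmannElmanto}. We call $X$
\emph{birationally contractible} if $\Lbir X\simeq *$. Every pointed
map from such an $X$ to a birational space is then null.

We call a sheaf $\bN$ birational if $\bN_{-1}=0$. By (M4) it has no
higher cohomology on smooth schemes, and its sections depend only on
function fields. Thus $K(\bN,m)$ is a birational space. By the
hypercohomology spectral sequence, so is the space associated with any
complex whose cohomology sheaves are birational. Voevodsky's
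cancellation theorem gives
\begin{equation}\label{eq:cancellation}
 \Omega_{\Gm}K(\Z(2),3)\simeq K(\Z(1),2)=B\Gm,\qquad
 (\cH^j)_{-1}=0\quad(j\neq2).
\end{equation}
Recall also that $\cH^j=0$ for $j>2$.

\begin{lemma}\label{lem:contractible}
The spaces $G$, $BG$, and $\mathcal K=K(\Z(2),2)$ are birationally
contractible.
\end{lemma}

\begin{proof}
The big cell of $G$ is open in an affine space. This proves the claim
for $G$ and its powers, and hence for the bar construction $BG$.

The map $\mathcal K\to\Lbir\mathcal K$ is a map of grouplike
$E_\infty$-monoids. Deloop it sectionwise to a map of presheaves of
connective spectra. The source sheafifies to $\Z(2)[2]$, since this
complex has no cohomology sheaves in positive degrees. The target
$\mathcal L$ is $\A^1$-invariant, inverts dense open immersions, and
takes disjoint unions to products. These last two properties imply
Nisnevich excision.

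For smooth $X$ we have
$\mathcal L(X\times\Gm)\simeq\mathcal L(X\times\A^1)\simeq\mathcal L(X)$.
Thus $\mathcal L$ is right orthogonal to the localizing subcategory of
$S^1$-spectra generated by the objects $X_+\wedge\Gm$. By Levine's
theorem, $\Z(2)[2]$ belongs to that subcategory
\cite[Theorems~9.0.3 and~10.5.1]{Levine}; see also
\cite[\S5]{BachmannElmanto}. The localization map
$\mathcal K\to\Lbir\mathcal K$ is therefore null, so its target is
contractible.
\end{proof}

Central extensions of $G$ by $\KM_2$ are classified, functorially in
$G$, by the Weyl-invariant integral quadratic forms on the coroot
lattice. The same forms describe $H^1(G,\KM_2)\cong\Z$
\cite[\S4]{BrylinskiDeligne}; see also \cite{EKLV}. The form with
value one on the coroots of long roots gives a pointed map
$BG\to K(\KM_2,2)$. The truncation $\tau_{\leq1}\Z(2)$ has birational
cohomology sheaves. By Lemma~\ref{lem:contractible}, this map thus
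lifts uniquely to the \emph{basic class}
\[
 c:BG\longrightarrow K(\Z(2),4),\qquad\text{and we put }\rho=\Omega c.
\]
For the same reason $H^3(G,\Z(2))=H^1(G,\KM_2)=\Z\rho$. A homomorphism
that identifies a long root $SL_2$ with a long root $SL_2$ preserves
$c$. For $SL_N$, the class $c$ is the second Chern class up to sign.

\begin{lemma}\label{lem:fiber}
The fiber $F_G$ of $\rho$ is connected and birationally contractible,
and $\bpi_1(F_G)$ is abelian.
\end{lemma}

\begin{proof}
On a long root subgroup $SL_2\simeq\PP^1\wedge\Gm$, the class $\rho$
is a generator. It induces the surjection $\KMW_2\to\KM_2$ on
$\bpi_1$, up to sign. Hence $F_G$ is connected. It is the loop space
of the fiber of $c$, so its fundamental sheaf is abelian.

The map $F_G\to G$ is an effective epimorphism of Nisnevich sheaves,
and its \v Cech nerve has terms $F_G\times\mathcal K^j$. After applying
$\Lbir$, this simplicial object is constant by
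Lemma~\ref{lem:contractible}. Therefore
$\Lbir F_G\simeq\Lbir G\simeq*$.
\end{proof}

\begin{proposition}\label{prop:deloop}
Let $F$ be a pointed, connected, birationally contractible motivic
space with abelian $\bpi_1$. Suppose that $\Omega_{\Gm}F$ is
$(n-1)$-connected, where $n\geq2$. Then $F$ is $(n-1)$-connected. If
$\bP=\bpi_n(\Omega_{\Gm}F)$ is presented, the counit
$\bP(1)\to\bpi_n(F)$ is an isomorphism.
\end{proposition}

\begin{proof}
Suppose that $F$ is $(i-1)$-connected and $1\leq i<n$. By (M3),
$\bpi_i(F)$ is birational. The Postnikov map $F\to K(\bpi_i(F),i)$ is
then null, and it induces the identity on $\bpi_i$. So
$\bpi_i(F)=0$. The first assertion follows by induction.

Put $\bM=\bpi_n(F)$, so that $\bM_{-1}=\bP$. By \eqref{eq:unit} and
the triangle identity, the counit $\bP(1)\to\bM$ is an isomorphism
after contraction. Its kernel and cokernel are thus birational.
For birational $\bN$ we have
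$\Hom(\bM,\bN)=\widetilde H^n(F,\bN)=0$, so the cokernel vanishes.

Let $\bN$ now be the kernel. There is a fiber sequence
\[
 K(\bP(1),n)\longrightarrow K(\bM,n)\longrightarrow K(\bN,n+1).
\]
Every pointed map $F\to K(\bN,n+1)$ is null. Hence the Postnikov map
of $F$ lifts to $K(\bP(1),n)$, and on $\bpi_n$ this lift splits the
counit. Thus $\bN$ is a quotient of $\bP(1)$. But
$\Hom(\bP(1),\bN)=\Hom(\bP,\bN_{-1})=0$, so $\bN=0$.
\end{proof}

\section{The Bruhat cells of the affine Grassmannian}
\label{sec:cells}

From now on $G$ is not of symplectic type; this excludes $A_1$ and
$B_2$. We set $n(G)=2$ in types $A_2$ and $G_2$.

Let $\Gr$ be the affine Grassmannian, the ind-projective sheaf quotient
of $G(R(\!(t)\!))$ by $G(R[[t]])$. We restrict it, and its possibly
singular subschemes, to sheaves on smooth $k$-schemes. The main theorem
of \cite{BachmannGr} gives a pointed motivic equivalence
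\begin{equation}\label{eq:loops}
 \Omega_{\Gm}G\simeq\Gr,
\end{equation}
natural in $G$. For finite $k$, its input is supplied by \cite{AHW3}.

Use Bourbaki numbering, with $0$ for the affine node. Let $W^0$ be the
set of minimal representatives of the affine Weyl group modulo the
finite Weyl group. Each $w\in W^0$ gives a point $x_w\in\Gr$ and a
Schubert cell
\[
 C_w=U_wx_w\cong\A^{\ell(w)},\qquad
 \overline{C_w}=\coprod_{v\leq w}C_v
\]
\cite[\S8]{PappasRapoport}. Here $U_w$ is the product of the root
groups of the positive affine roots made negative by $w^{-1}$.

An \emph{ideal} will mean a finite subset $I\subset W^0$ closed
downward in the Bruhat order. Let $Y_I$ be the reduced union of its
cells. A connected smooth scheme is integral. Consequently, as sheaves
on smooth schemes,
\begin{equation}\label{eq:union}
 \Gr=\bigcup_IY_I,\qquad
 Y_{I\cup I'}=Y_I\amalg_{Y_{I\cap I'}}Y_{I'}.
\end{equation}
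The second formula is a pushout along monomorphisms, and so a homotopy
pushout.

\begin{proposition}\label{prop:cells}
Let $w$ be a maximal element of an ideal $I$, of length $m\geq1$, and
put $I'=I\setminus\{w\}$. There is a cocartesian square of motivic
spaces
\[
\begin{array}{ccc}
 \A^m\setminus0&\longrightarrow&Y_{I'}\\
 \downarrow&&\downarrow\\
 *&\longrightarrow&Y_I.
\end{array}
\]
\end{proposition}

\begin{proof}
We first recall the local product structure of $\Gr$; compare
\cite[\S3]{dCHL}. Put $\cN(R)=\ker(G(R[t^{-1}])\to G(R))$. The orbit
map $\cN\to\Gr$ at $x_e$ is an open immersion
\cite[Lemma~3.1]{HainesRicharz}. For $v\in W^0$, let
$\cN_v=\dot v\cN\dot v^{-1}$. Then $V_v=\cN_vx_v\cong\cN_v$ is an open
neighborhood of $x_v$.

Extend the maximal torus by loop rotation, and choose a cocharacter
$\nu$ that is positive on all positive affine roots. It preserves
each $V_v$. Let $\cN_v^-\subset\cN_v$ consist of the elements $g$ for
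which $\nu(a)g\nu(a)^{-1}$ extends to $a=\infty$ with value $1$. We
claim that multiplication gives isomorphisms of functors
\begin{equation}\label{eq:product}
 U_v\times\cN_v^-\cong\cN_v\cong\cN_v^-\times U_v.
\end{equation}
Conjugate by $\dot v^{-1}$ and consider the smooth connected unipotent
groups $\ker(G(R[t^{-1}]/t^{-j})\to G(R))$. The conjugated cocharacter
acts on them with nonzero weights. Each is therefore the product, in
either order, of its subgroups of positive and negative weights
\cite[Proposition~2.1.12]{CGP}. For large $j$, the positive subgroup is
$\dot v^{-1}U_v\dot v$. Passing to the limit factors every element of
$\cN(R)$ inside $G(R[[t^{-1}]])$. The positive factor is polynomial in
$t^{-1}$, and hence so is the negative factor. Its conjugate by the
cocharacter is polynomial in $t^{-1}$ and has coefficients in
$R[a^{-1}]$. This proves \eqref{eq:product}.

Put $S_v=\cN_v^-x_v$. The action gives $V_v\cong U_v\times S_v$, and
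$\nu$ gives an $\A^1$-contraction of $S_v$ to $x_v$.

Since $\nu$ has positive weights on every cell, its fixed points are
the $x_v$. For a geometric point $x$ of $\Gr$, define $b(x)\in W^0$ by
$\lim_{a\to\infty}\nu(a)x=x_{b(x)}$. If $b(x)=v$, then $x\in V_v$,
because $V_v$ is open and stable. If $y\in C_v$, then $b(y)\leq v$,
with equality only for $y=x_v$. By \eqref{eq:product}, a point of
$V_v$ has the form $gy$ with $g\in\cN_v^-$ and $y\in C_v$, and
$b(gy)=b(y)$. Thus $b\leq v$ on $V_v$, with equality exactly on $S_v$.

It follows that the open set $O_I=\bigcup_{v\in I}V_v$ is the locus
$b\in I$. It contains $Y_I$, and
$V_w\cap O_{I'}=(U_w\setminus1)\times S_w$. Let $Y=Y_{I_1}$ for an
ideal $I_1\supset I$. Since $Y$ is stable under $U_w$, we obtain a
Zariski square
\begin{equation}\label{eq:zariski}
\begin{array}{ccc}
 (U_w\setminus1)\times(Y\cap S_w)&\longrightarrow&Y\cap O_{I'}\\
 \downarrow&&\downarrow\\
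 U_w\times(Y\cap S_w)&\longrightarrow&Y\cap O_I.
\end{array}
\end{equation}
It is homotopy cocartesian after restriction to smooth schemes. As
$Y$ is closed and stable under $\nu$, the contraction of $S_w$
restricts to $Y\cap S_w$. The left column is therefore equivalent to
$\A^m\setminus0\to*$, compatibly with enlarging $I_1$.

Induction on $|I|$, starting from the empty ideal, now shows that
enlarging $I_1\supset I$ induces an equivalence on $Y_{I_1}\cap O_I$.
In particular $Y_{I'}=Y_{I'}\cap O_{I'}\to Y_I\cap O_{I'}$ is an
equivalence. Taking $Y=Y_I$ in \eqref{eq:zariski} gives the required
square.
\end{proof}

By \eqref{eq:cancellation} and \eqref{eq:loops}, the map
$\Omega_{\Gm}\rho$ is a map $\lambda:\Gr\to B\Gm$. Since $B\Gm$ is
$\A^1$-local, $\lambda$ classifies a $\Gm$-torsor of sheaves
$\tGr\to\Gr$. Write $\tY_I$ for its restriction to $Y_I$. Pullback
along $*\to B\Gm$ commutes with motivic localization and with colimits
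\cite[Proposition~3.15]{Hoyois}. Hence
\begin{equation}\label{eq:cover}
 \tGr\simeq\Omega_{\Gm}F_G.
\end{equation}
Moreover, in the situation of Proposition~\ref{prop:cells}, the map
$\tY_{I'}\to\tY_I$ is a cobase change of the projection
\begin{equation}\label{eq:attach}
 (\A^m\setminus0)\times\Gm\longrightarrow\Gm.
\end{equation}

\begin{lemma}\label{lem:degree}
The torsor $\tGr$ has degree $\pm1$ on the Schubert line
$\overline{C_{s_0}}\cong\PP^1$.
\end{lemma}

\begin{proof}
Let $e$ be this degree. All cells outside the line have dimension at
least two. By Proposition~\ref{prop:cells}, $\Gr$ is connected and
$\KMW_1=\bH_1(\PP^1)\to\bH_1(\Gr)$ is surjective. Thus the image of
$\lambda_*:\bH_1(\Gr)\to\Gm$ is the subsheaf of $e$-th powers.
On the other hand, a long root subgroup $\PP^1\wedge\Gm\to G$ has an
adjoint $f:\PP^1\to\Gr$. The composite $\lambda f$ has degree $\pm1$,
because $\rho$ restricts to a generator. So $\lambda_*$ is a
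surjection of Nisnevich sheaves, which forces $e=\pm1$.
\end{proof}

Let $J$ be a proper connected subdiagram of the affine Dynkin diagram
containing $0$. The elements of $W^0$ in the Weyl group of $J$ form an
ideal, and we denote its Schubert variety by $Y_J$. It is the orbit of
$x_e$ under the parahoric subgroup of $J$, hence the flag variety of
type $J$ for the maximal parabolic at $0$. We only need cases in which
$0$ is the node of the standard representation:
\[
 Y_J\cong\PP^m\ \text{ for }A_m,\qquad
 Y_J\cong Q^{2m-2}\ \text{ for }D_m,\qquad
 Y_J\cong Q^{2m-1}\ \text{ for }B_m.
\]
Here $Q^d$ is the split projective quadric, and $D_3=A_3$ with $0$ in
the middle. In each case the Picard group is generated by
$\mathcal O(1)$. By Lemma~\ref{lem:degree}, $\tY_J$ is the punctured
affine cone over $Y_J$.

We count cells using Bott's formula \cite{Bott}
\begin{equation}\label{eq:bott}
 \sum_{w\in W^0}q^{\ell(w)}=\prod_{i=1}^r(1-q^{e_i})^{-1},
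\end{equation}
where $1=e_1<e_2\leq\cdots\leq e_r$ are the exponents of $G$.

\begin{proposition}\label{prop:connected}
Put $n=n(G)$. The space $\tGr$ is $(n-1)$-connected. If an ideal $I$
contains all elements of length at most $n+1$, then
$\bpi_n(\tGr)\cong\bH_n(\tY_I)$.
\end{proposition}

\begin{proof}
We have $n=e_2$, except in types $G_2$ and $F_4$, where $n<e_2$. By
\eqref{eq:bott}, there is exactly one cell in each dimension below
$n$. In every type, the affine diagram contains a chain $J$ of type
$A_n$ starting at $0$. Thus $Y_J=\PP^n$ contains all these cells, and
$\tY_J=\A^{n+1}\setminus0$ is $(n-1)$-connected.

Every other cell has dimension $m\geq n$. After motivic localization,
the map \eqref{eq:attach} has $(m-2)$-connected fibers. So does any
cobase change of it in Nisnevich sheaves of spaces. By (M1), attaching
these cells preserves $(n-1)$-connectedness.

The cofiber of \eqref{eq:attach} is
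$(\A^m/(\A^m\setminus0))\wedge(\Gm)_+$, whose reduced homology vanishes
below degree $m$. Cells of dimension at least $n+2$ therefore do not
change $\bH_n$. The Hurewicz theorem finishes the proof.
\end{proof}

\section{The comparison with weight-two motivic cohomology}
\label{sec:comparison}

We begin with the homology of the cones over quadrics. Fix $n\geq2$
and put $m=n+1$. For $x,y\in\A^m$ and $z\in\A^1$, set
\[
 \cQ=\{(x,y)\neq0:x\cdot y=0\},\qquad
 \cQ'=\{(x,y,z)\neq0:x\cdot y=z^2\}.
\]
Let $\sigma$ exchange $x_m$ and $y_m$. Put $A=\{y=0\}\subset\cQ$,
$A'=\sigma A$, and $D=A\cap A'$. Both $A$ and $A'$ are copies of
$\A^m\setminus0$ with coordinates $(x_1,\dots,x_n,s)$, where $s=x_m$
on $A$ and $s=y_m$ on $A'$. In each of them, $D$ is the locus $s=0$.

The inclusion of $D$ in $A$ or $A'$ has a standard nullhomotopy: move
$s$ from $0$ to $1$, and then scale $x_1,\dots,x_n$ to $0$. The two
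nullhomotopies define a map $\Sigma D\to A\cup A'$, where the union is
that of sheaves on smooth schemes. This map and the two inclusions
give
\[
 \xi:\KMW_n\to\bH_n(A\cup A'),\qquad
 a,a':\KMW_{n+1}\to\bH_n(A\cup A').
\]
By Mayer--Vietoris, $A\cup A'$ has no reduced homology below degree
$n$, and $(a,a',\xi)$ is a direct sum decomposition of
$\bH_n(A\cup A')$. Also $\sigma_*a=a'$ and $\sigma_*\xi=-\xi$. We keep
the same letters for the composite maps to $\bH_n(\cQ)$.

\begin{lemma}\label{lem:cones}
The reduced homology of $\cQ$ and $\cQ'$ vanishes below degree $n$.
Moreover:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $(a,\xi):\KMW_{n+1}\oplus\KMW_n\to\bH_n(\cQ)$ is an isomorphism.
\item In $\bH_n(\cQ)$ we have $a'=a\epsilon+\xi\beta$, where $\beta$
is a unit multiple of $\eta$.
\item The inclusion $A\subset\cQ'$ induces
$\bH_n(\cQ')\cong\KMW_{n+1}/h=\bI^{n+1}$.
\end{enumerate}
\end{lemma}

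\begin{proof}
The locus $Z=\{x=0\}\cong\A^m\setminus0$ has codimension $n$ in $\cQ$,
and its complement is a vector bundle over $A$. Its normal bundle is
the kernel of $x\mapsto x\cdot y$ on the trivial bundle of rank $m$.
We orient it by this description. By purity, the cofiber of
$A\to\cQ$ is its Thom space, which is $(n-1)$-connected. By (M4),
\[
 H^n_Z(\cQ,\bP)=\bP_{-n}(Z)=\bP_{-n}(k)
\]
for every $\bP$. This proves the vanishing for $\cQ$ and gives an
exact sequence
\[
 \KMW_{n+1}\xrightarrow{a}\bH_n(\cQ)\xrightarrow{p}\KMW_n
 \longrightarrow0.
\]
The affine space $\{s=1\}\subset A'$ is a normal slice to $Z$, and
the rest of the homotopies defining $\xi$ avoids $Z$. So $p\xi$ is an
isomorphism.

To split $a$, write $q(x,y)=x\cdot y$, let $b_q$ be its polar form,
and put $\mathcal S=\{q=1\}$. Projection to $x$ is an equivalence
$\mathcal S\to A$. The variety
\[
 V=\{(v,u)\in\cQ\times\mathcal S:b_q(v,u)=1\}
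\]
is an affine bundle over $\cQ$. Its projection to $\mathcal S$ has
the section $(x,y)\mapsto((x,0),(x,y))$, which lies over the
equivalence $\mathcal S\to A$. Hence
$r:\cQ\simeq V\to\mathcal S\simeq A$ is a retraction. This proves (1).

Write $a'=a\alpha+\xi\beta$, with $\alpha\in\GW(k)$ and
$\beta\in\KMW_{-1}(k)=W(k)\eta$. The subvariety $A'$ meets $Z$
transversally along the punctured $s$-axis. There the coordinate frame
$x_1,\dots,x_n$ differs from the chosen orientation by $\pm s$. The
Thom class therefore restricts to the cocycle $\langle\pm s\rangle$ on
this axis. The isomorphism $H^n(A',\KMW_n)\cong\KMW_{-1}(k)$ takes the
residue at $s=0$. Since $\langle s\rangle=1+\eta[s]$, that residue is
$\langle\pm1\rangle\eta$. Thus $pa'$, and hence $\beta$, is a unit
multiple of $\eta$.

Applying $\sigma_*$ gives
$a=a'\alpha-\xi\beta=a\alpha^2+\xi(\beta\alpha-\beta)$. So
$\beta\alpha=\beta$, and $\alpha$ has image $1$ in $W(k)$. Next, the
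projection $V\to\mathcal S$ commutes with $\sigma$. On $\mathcal S$,
the involution preserves the locus $x_1=\cdots=x_n=0$ and its normal
frame, and inverts the unit $x_m$ there. Since $[s^{-1}]=\epsilon[s]$,
it has degree $\epsilon$. Therefore
\[
 \epsilon=r_*a'=\alpha+(r_*\xi)\beta.
\]
The last term is a multiple of $\eta$ and has rank zero. Thus $\alpha$
has rank $-1$ and Witt class $1$, which means $\alpha=\epsilon$. This
proves (2).

For (3), the locus $Z'=\{x=0,z=0\}\cong\A^m\setminus0$ has codimension
$m$ in $\cQ'$. Its complement is an affine bundle over $A$. The
vanishing for $\cQ'$ follows, and $H^n(\cQ',\bP)$ is the kernel of
\[
 \bP_{-m}(k)=H^n(\cQ'\setminus Z',\bP)\longrightarrow
 H^m_{Z'}(\cQ',\bP)\subset\bP_{-m}(k(Z')).
\]
An element $f$ of the source is represented by $[x_m]f$ on the locus
$x_1=\cdots=x_n=0$. On the closure of this locus $x_m=z^2/y_m$. At the
generic point of $Z'$, the function $y_m$ is a unit and $z$ is a
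uniformizer. Since $[z^2]=h[z]$, and $h\langle u\rangle=h$ for every
unit $u$, the residue is $hf$. Hence
$H^n(\cQ',\bP)=\Hom(\KMW_{n+1}/h,\bP)$ naturally in $\bP$, as required.
\end{proof}

Put $\bP_G=\bpi_n(\tGr)$, where $n=n(G)$. By \eqref{eq:cancellation}
and \eqref{eq:cover}, we also have
$\bP_G=\bpi_n(\Gr)=\bpi_n(G)_{-1}$.

\begin{table}[htbp]
\caption{Subdiagrams whose Schubert varieties contain all cells of
dimension at most $n+1$. The fourth column counts the cells of $\Gr$ of
dimensions $n$ and $n+1$.}
\label{tab:cells}
\centering\small
\begin{tabular}{lllcl}
\toprule
$G$ & subdiagrams $J$ & varieties $Y_J$ & cells & $\bP_G$\\
\midrule
$A_r$ & $\{r,0,1\}$, $\{0,1,2\}$, $\{0,r,r-1\}$
 & $Q^4,\PP^3,\PP^3$ & $2,3$ & $\KM_2$\\
$B_4$ & $0123$, $0234$ & $Q^6,Q^7$ & $2,2$ & $\KMW_3\oplus\bI^4$\\
$D_4$ & $0123$, $0124$, $0234$ & $Q^6,Q^6,Q^6$ & $3,3$
 & $(\KMW_3)^2\oplus\bI^4$\\
$D_5$ & $0123$, $0234$, $0235$ & $Q^6,\PP^4,\PP^4$ & $2,3$ & $\KMW_3$\\
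$B_{\geq5},D_{\geq6}$ & $0123$, $0234$ & $Q^6,\PP^4$ & $2,2$ & $\KMW_3$\\
$F_4$ & $0123$ & $Q^7$ & $1,1$ & $\bI^4$\\
$E_6$ & $02435$, $02431$, $02456$ & $Q^8,\PP^5,\PP^5$ & $2,3$ & $\KM_4$\\
$E_7$ & $013425$, $013456$ & $Q^{10},\PP^6$ & $2,2$ & $\KMW_5$\\
$E_8$ & $08765432$, $08765431$ & $Q^{14},\PP^8$ & $2,2$ & $\KMW_7$\\
\bottomrule
\end{tabular}
\end{table}

\begin{proposition}\label{prop:table}
For $G$ as in the main theorem, $\bP_G$ is given by
Table~\ref{tab:cells}, and by $\bP_G\cong\KMW_3\oplus\bI^4$ in type
$B_3$.
\end{proposition}

\begin{proof}
The cell numbers in the table come from \eqref{eq:bott}. The listed
varieties have that many distinct cells in dimensions $n$ and $n+1$,
so their union contains all cells of dimension at most $n+1$. By
Proposition~\ref{prop:connected}, it suffices to compute $\bH_n$ of the
union of their cones. The intersection of $Y_J$ and $Y_{J'}$ is the
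variety of the component of $0$ in $J\cap J'$. In each gluing below,
the intersection has no reduced homology in degree $n-1$. Thus
\eqref{eq:union} gives a pushout on $\bH_n$. Note that the cone over
$\PP^{n+1}$ has $\bH_n=0$.

In types $E_7$, $E_8$, and $B_r,D_r$ with $r\geq5$, the projective
spaces are attached to $Q^{2n}$ along one of its two Schubert
subspaces $\PP^n$. Hence $\bP_G=\operatorname{coker}(a)=\KMW_n$. In
types $A_r$ and $E_6$, one projective space is attached along each of
these two subspaces. Lemma~\ref{lem:cones}(2) gives
$\bP_G=\operatorname{coker}(a,a')=\KM_n$. Type $F_4$ is
Lemma~\ref{lem:cones}(3). In type $B_4$, the two quadrics meet in a
$\PP^3$, and the pushout is $\KMW_3\oplus\KMW_4/h$.

In type $D_4$, let $A_1,A_2,A_3$ be the cones over the three spaces
$\PP^3$, with $A_1$ belonging to the subdiagram $012$. They meet
pairwise in the cone $D$ over $\PP^2$. Choose linear coordinates on $D$
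and extend them to each $A_i$. As above, this gives maps $a_i$ and
$\xi_{ij}$, with $\xi_{12}+\xi_{23}=\xi_{13}$. The sheaf
$\bH_3(A_1\cup A_2\cup A_3)$ is the direct sum of the sources of
$a_1,a_2,a_3,\xi_{12},\xi_{13}$.

Each pair $A_i,A_j$ lies in one of the three quadric cones. After
rescaling its equation, our coordinates extend to hyperbolic
coordinates in which this pair is $A,A'$. By Lemma~\ref{lem:cones},
attaching the three cones imposes exactly the relations
\[
 a_2=a_1\epsilon+\xi_{12}\beta,\qquad
 a_3=a_1\epsilon+\xi_{13}\beta,\qquad
 a_3=a_2\epsilon+\xi_{23}\beta.
\]
The first two eliminate $a_2$ and $a_3$. Since $\epsilon^2=1$ and
$\beta\epsilon=\beta$, the third becomes $a_1(1-\epsilon)=a_1h=0$.
Therefore
\begin{equation}\label{eq:d4}
 \bP_{\Spin_8}\cong\bI^4a_1\oplus\KMW_3\xi_{12}\oplus\KMW_3\xi_{13}.
\end{equation}

Finally, $\Spin_8/\Spin_7$ is the affine quadric
$\mathcal S\simeq\A^4\setminus0$ of split octonions of norm one. Left
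multiplication gives a pointed map $\mathcal S\to SO_8$. It lifts to
$\Spin_8$, because $\mathcal S$ has trivial Picard group and only
constant units. The lift is a section, so
\begin{equation}\label{eq:spin-product}
 \Spin_8\cong\mathcal S\times\Spin_7
\end{equation}
as pointed varieties. Taking $\bpi_3$ and contracting identifies
$\bP_{\Spin_7}$ with the kernel of a split surjection
$\bP_{\Spin_8}\to\KMW_3$.

The root groups of the subdiagram $012$ lie in the loop group of
$\Spin_7$, so this surjection kills $\bI^4a_1$. On the other two
summands of \eqref{eq:d4}, it is a unimodular row of length two over
the commutative ring $\GW(k)$. Such a row is the first row of an
invertible matrix. Its kernel is thus $\KMW_3$, which gives the
formula for $B_3$.
\end{proof}

\begin{theorem}\label{thm:fiber}
For every $G$ not of symplectic type, $F_G$ is $(n(G)-1)$-connected.
For $G$ as in the main theorem, $\bpi_{n(G)}(F_G)\cong\bM_G$.
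\end{theorem}

\begin{proof}
By Lemma~\ref{lem:fiber}, \eqref{eq:cover}, and
Proposition~\ref{prop:connected}, Proposition~\ref{prop:deloop}
applies to $F_G$. The sheaves of Proposition~\ref{prop:table} are
presented, and $\bP_G(1)=\bM_G$ by \eqref{eq:unit}.
\end{proof}

It remains to show that the connecting map $\cH^{2-n}\to\bM_G$ is
zero. We use the following known fact; compare \cite{Kahn}.

\begin{lemma}\label{lem:divisible}
For every field $K$ and every $j\leq0$, the group $H^j(K,\Z(2))$ is
uniquely divisible.
\end{lemma}

\begin{proof}
By continuity, assume that $K$ is finitely generated over its prime
field. For $j\leq0$ and $l$ invertible in $K$, the
Beilinson--Lichtenbaum theorem in weight two gives
$H^j(K,\Z/l(2))=H^j_{\text{\'et}}(K,\mu_l^{\otimes2})$
\cite{SuslinVoevodsky}. For $l$ a power of the characteristic, these
groups vanish \cite{GeisserLevine}. Thus $H^j(K,\mathbb Q/\Z(2))$ is
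zero for $j<0$ and finite for $j=0$. By the coefficient sequence,
$H^j(K,\Z(2))$ is torsion-free, and the divisible group
$H^j(K,\Z(2))\otimes\mathbb Q/\Z$ is finite, hence zero.
\end{proof}

\begin{lemma}\label{lem:sl}
For $i\geq3$, the map $\rho_*:\bpi_i(SL_{i+1})\to\cH^{3-i}$ is
surjective.
\end{lemma}

\begin{proof}
It suffices to check this on function fields $K$. The slices of the
$K$-theory spectrum are $s_q\KGL=\Sigma^{2q,q}H\Z$, and the associated
spectral sequence converges strongly \cite{Levine}. The slices $s_0$
and $s_1$ contribute only to $K_0(K)$ and $K_1(K)$. We therefore have
an edge map
\[
 K_{i+1}(K)\longrightarrow H^{3-i}(K,\Z(2)),
\]
whose image consists of the permanent cycles.

Consider the differential from this term to weight $2+d$, and assume
that the earlier ones vanish. Its image is divisible by
Lemma~\ref{lem:divisible}. The Adams operation $\psi^l$ on $\KGL[1/l]$
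acts on $s_q$ by $l^q$ \cite{Riou}. After inverting $l$, the image is
therefore killed by $l^d-1$, and so it is zero. Taking $l=2$ and $l=3$
shows that the differential vanishes. By induction, the edge map is
surjective.

The map $\bpi_i(SL_{i+1})(K)\to K_{i+1}(K)$ is surjective as well,
since $SL_{N+1}/SL_N\simeq\A^{N+1}\setminus0$ is $(N-1)$-connected.
The reduced class of the universal bundle on $BSL_{i+1}$ has trivial
rank and determinant, so it lifts to the effective cover $f_2\KGL$.
The composite surjection $\bpi_i(SL_{i+1})(K)\to H^{3-i}(K,\Z(2))$ is
consequently induced by an element of $H^3(SL_{i+1},\Z(2))=\Z\rho$.
Hence $\rho_*$ is surjective.
\end{proof}

\begin{proposition}\label{prop:surjective}
For $G$ as in the main theorem, $\rho_*:\bpi_{n+1}(G)\to\cH^{2-n}$ is
surjective.
\end{proposition}

\begin{proof}
The root systems $A_r,E_6,E_7,E_8$ contain subsystems of types
$A_3,A_5,A_6,A_8$, respectively. These give homomorphisms
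$SL_{n+2}\to G$ preserving the basic class, and Lemma~\ref{lem:sl}
applies.

Now let $G=\Spin_8$, and let $\partial:\cH^{-1}\to\bM_G$ be the
connecting map. A pinned triality automorphism $\tau$ preserves $c$.
It therefore induces a self-map of $F_G$ with $\tau_*\partial=\partial$,
and a compatible automorphism of the torsor $\tGr$. The latter permutes
$A_1,A_2,A_3$ cyclically and acts linearly on $D$.

Put $\Lambda=\ker(\Z^3\to\Z)$, where the map is the sum. By
Mayer--Vietoris, the quotient of $\bH_3(A_1\cup A_2\cup A_3)$ by the
images of the $a_i$ is $\Lambda\otimes\bH_2(D)$, equivariantly for
$\tau$. The relations preceding \eqref{eq:d4} show that the
corresponding quotient of $\bP_G$ is $\Lambda\otimes\KM_3$. Linear
automorphisms of $D$ act trivially on $\bH_2(D)/\eta=\KM_3$, so
$1+\tau_*+\tau_*^2=0$ on this quotient. The counit in
Proposition~\ref{prop:deloop} is natural. We obtain an exact sequence
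\[
 0\longrightarrow(\bI^5)^3\longrightarrow\bM_G\longrightarrow
 \Lambda\otimes\KM_4\longrightarrow0,
\]
with $1+\tau_*+\tau_*^2=0$ on the last term.

Over a function field $K$, the image of $\partial$ is divisible and
fixed by $\tau_*$. Its image in the last term is thus divisible and
killed by $3$, hence zero. The first term has no nonzero divisible
subgroup. In characteristic two it is killed by $2$. Otherwise this
follows from $2\in I(K)$ and the Arason--Pfister theorem
$\bigcap_jI^j(K)=0$. So $\partial=0$.

The groups $B_r,D_r$ with $r\geq4$ and $F_4$ have $n=3$. They receive a
homomorphism from $\Spin_8$ preserving the basic class, which proves
the claim for them. Finally, \eqref{eq:spin-product} gives
$\bpi_4(\Spin_8)=\bpi_4(\mathcal S)\oplus\bpi_4(\Spin_7)$. The class
$\rho$ vanishes on $\mathcal S\simeq S^3\wedge\Gm^{\wedge4}$, since this
sphere has no reduced motivic cohomology in weight two. The claim for
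$\Spin_7$ follows.
\end{proof}

\begin{proof}[Proof of the main theorem]
Take the long exact homotopy sequence of $F_G\to G\to K(\Z(2),3)$, and
apply Theorem~\ref{thm:fiber} and Proposition~\ref{prop:surjective}.
\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{Comparison with Morel--Sawant and flag varieties}

Since $n(G)\geq2$, Theorem~\ref{thm:fiber} gives $\bpi_1(G)\cong\KM_2$
in every nonsymplectic type. This is the nonsymplectic case of the
theorem of \cite{MorelSawant}. Our proof did not use that theorem or
Matsumoto's presentation of $K_2$.

For the rest of the section, $G$ is as in the main theorem and
$n=n(G)$.

\begin{corollary}
For $2\leq i<n$, we have $\bpi_i(G/B)\cong\cH^{3-i}$, and
$\bpi_n(G/B)$ is an extension of $\cH^{3-n}$ by $\bM_G$. In
particular, outside type $A$,
\[
 \bpi_2(G)\cong\bpi_2(G/B)\cong\mathbf K_3^{\mathrm{ind}}.
\]
\end{corollary}

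\begin{proof}
The map $G/T\to G/B$ is an equivalence, and $G\to G/T$ is a torsor
under a split torus. Hence $\bpi_i(G)\cong\bpi_i(G/B)$ for $i\geq2$.
\end{proof}

\subsection{Torsors on smooth affine schemes}

For a smooth affine $k$-scheme $X$, the set $H^1_{\mathrm{Nis}}(X,G)$ is
the set of $\A^1$-homotopy classes of maps $X\to BG$ \cite{AHW2,AHW3}.
The basic class thus gives a map
\[
 c:H^1_{\mathrm{Nis}}(X,G)\longrightarrow H^4(X,\Z(2))=CH^2(X).
\]

\begin{theorem}\label{thm:torsors}
If $\dim X\leq n$, the map $c$ is bijective. If $\dim X=n+1$, it is
surjective, and each fiber is in bijection with the cokernel of a
homomorphism
\[
 H^1(X,\KM_2)\longrightarrow H^{n+1}(X,\bM_G).
\]
\end{theorem}

\begin{proof}
The fiber of $BG\to K(\Z(2),4)$ is $n$-connected, with
$\bpi_{n+1}=\bM_G$. The target is simply connected, so the
Moore--Postnikov tower consists of principal fibrations. At the stage
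belonging to $\bpi_i$ of the fiber, the obstruction to lifting lies in
$H^{i+1}(X,\bpi_i)$, and $H^i(X,\bpi_i)$ acts transitively on the
lifts. Nisnevich cohomology vanishes above $\dim X$. This proves the
first assertion and the surjectivity.

If $\dim X=n+1$, only the stage $i=n+1$ contributes. Each fiber of $c$
is then an orbit of $H^{n+1}(X,\bM_G)$. The stabilizer is the image of
the fundamental group of the mapping space from $X$ to $K(\Z(2),4)$.
That group is $H^3(X,\Z(2))=H^1(X,\KM_2)$.
\end{proof}

For $E_6,E_7,E_8$, the groups $H^{n+1}(X,\bM_G)$ are the Chow group
$CH^5(X)$ and the Chow--Witt groups $\widetilde{CH}{}^6(X)$ and
$\widetilde{CH}{}^8(X)$, respectively.

\begin{corollary}\label{cor:sharp}
Let $G$ be of type $F_4$, $E_7$, or $E_8$ over $\R$, and let $X$ be the
sphere $x_0^2+\cdots+x_{n+1}^2=1$. There are infinitely many
nonisomorphic Nisnevich locally trivial $G$-torsors on $X$ with $c=0$.
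\end{corollary}

\begin{proof}
Write $n+1=2j$, so that $j\in\{2,3,4\}$. Then $X_{\mathbb C}$ is
equivalent to $S^j\wedge\Gm^{\wedge j}$ \cite{ADF}. It follows that
$H^3(X_{\mathbb C},\Z(2))=0$. By transfer, $H^1(X,\KM_2)$ is killed by
$2$. The real cycle class map
\[
 H^{n+1}(X,\bM_G)\longrightarrow H^{n+1}(X(\R),\Z)\cong\Z
\]
is nonzero on a class supported at a real point with coefficient of
nonzero signature \cite{Jacobson,HWXZ}. The cokernel in
Theorem~\ref{thm:torsors} is therefore infinite.
\end{proof}

\subsection{Non-stable \texorpdfstring{$K_1$}{K1}}

\begin{corollary}
Let $X=\operatorname{Spec}R$ be smooth over $k$. The homomorphism
\[
 G(R)/E(R)\longrightarrow H^1(X,\KM_2)
\]
induced by $\rho$ is bijective if $\dim X<n$ and surjective if
$\dim X=n$.
\end{corollary}

\begin{proof}
For split groups of rank at least two, $G(R)/E(R)$ is the group of
$\A^1$-homotopy classes of maps $X\to G$
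\cite[Theorem~1.3]{Stavrova}, \cite[\S4.3]{AHW2}, \cite{AHW3}. Apply
the preceding obstruction argument to $\rho$, whose fiber is
$(n-1)$-connected. Its Moore--Postnikov tower is principal because
$\rho$ is a loop map.
\end{proof}

\section{Example: the split group of type \texorpdfstring{$E_8$}{E8}}
\label{sec:e8}

For $E_8$, the chain $0,8,7,6,5,4$ gives a Schubert variety $\PP^6$.
The branch at node $4$ gives two spaces $\PP^7$. Both lie in $Q^{14}$,
and only one lies in a Schubert variety $\PP^8$. Attaching that
$\PP^8$ kills the summand $\KMW_8$ of Lemma~\ref{lem:cones}(1) and
leaves $\KMW_7$. Removing the $\Gm$-loop raises its weight by one. The
resulting sheaves are
\[
\begin{array}{c|c}
 i&\bpi_i(E_8)\\ \hline
 1&\KM_2\\
 2&\mathbf K_3^{\mathrm{ind}}\\
 3,\ 4,\ 5,\ 6&\cH^0,\ \cH^{-1},\ \cH^{-2},\ \cH^{-3}\\
 7&\text{an extension of }\cH^{-4}\text{ by }\KMW_8.
\end{array}
\]

We may take $k$ to be a prime field, so the table can be evaluated on
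every field $K$. The resulting groups are the homotopy groups of the
simplicial group $E_8(K[\Delta^\bullet])$ \cite{AHW2,AHW3}. By
Lemma~\ref{lem:divisible}, they are rational vector spaces in degrees
three through six. They vanish there exactly when the
Beilinson--Soul\'e conjecture holds for $K$ in weight two and degrees
$-3,\dots,0$.

The contractions do not depend on that conjecture. For $j\geq1$,
\[
 [S^i\wedge\Gm^{\wedge j},E_8]_{\A^1}\cong
 \begin{cases}
  0,&2\leq i\leq6,\\
  \KMW_{8-j}(k),&i=7.
 \end{cases}
\]
Over $\mathbb C$, the cases $i=7$ and $j=8,9$ give $\Z$ and $\Z/2$.
These agree with the classical groups $\pi_{15}(E_8)$ and
$\pi_{16}(E_8)$.

Finally, the subsystem $A_8\subset E_8$ gives a homomorphism
$SL_9\to E_8$ that preserves the basic class. Let $V$ and $V'$ be
vector bundles of rank nine with trivialized determinant on a smooth
affine scheme of dimension at most seven. By
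Theorem~\ref{thm:torsors}, they induce isomorphic $E_8$-torsors if and
only if $c_2(V)=c_2(V')$ in $CH^2$. By Corollary~\ref{cor:sharp}, the
basic class no longer classifies Nisnevich locally trivial
$E_8$-torsors in dimension eight.

\end{document}
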